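\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diver}{div}

\title[Generic non-uniqueness for LLG]{Generic non-uniqueness of weak solutions to the (eddy current) Landau--Lifshitz--Gilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Unconditionally convergent integrators for the Landau--Lifshitz--Gilbert equation (LLG) approximate weak solutions along subsequences, and the full sequence converges if the weak solution is unique. We prove that uniqueness fails generically. On every bounded Lipschitz domain $\omega\subset\R^3$, there is an open and dense set of initial data in $H^1(\omega;\Sp)$ each of which admits a continuum of weak solutions satisfying the energy inequality. Uniqueness also fails whenever some weak solution dissipates too much energy, or creates, moves, or destroys a Bloch point. If the energy inequality is relaxed by an arbitrarily small amount, then every initial datum, even a constant one, admits a continuum of solutions in the energy space. The results include stray field, anisotropy, and applied field, and they extend to the coupling with eddy currents (ELLG).
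\end{abstract}

\maketitle

\section{Introduction}

\subsection{State of the art}
The Landau--Lifshitz--Gilbert equation (LLG) governs the magnetization of a ferromagnetic body. In three dimensions, its standard global solution concept is that of Alouges and Soyeur~\cite{AS}: a weak solution has finite energy, satisfies the equation in variational form, and obeys an energy inequality. The midpoint scheme~\cite{BP}, the tangent plane scheme~\cite{Alouges}, its (almost) second-order versions~\cite{AKST,DPPRS}, and the BDF2 integrator~\cite{AFP} all converge towards such a solution, up to the extraction of a subsequence. Convergence of the full sequence follows if the weak solution is unique; see~\cite[Remarks~5(i) and~10(i)]{DPPRS}. This is the case as long as a sufficiently smooth solution exists~\cite{DS,DIP}, and then error estimates of high order are available as well~\cite{AFKL}.

It is known that uniqueness can fail. The examples in~\cite{AS} follow those of~\cite{Coron,BCGS} for the harmonic map heat flow. They start from very special data, namely singular weakly harmonic maps, for which the time-independent solution competes with a second one. More is known for the heat flow under symmetry assumptions. Uniqueness fails in two dimensions through reverse bubbling~\cite{Topping,BDH}, for axially symmetric maps in three dimensions through prescribed point singularities~\cite{BDP,Pisante}, and, in a stable way, for singular corotational data $\R^d\to\mathbb S^d$ with $3\le d\le6$~\cite{GGM}. For the elliptic problem, there are infinitely many weakly harmonic maps with given smooth nonconstant boundary values~\cite{Riviere}, and nonconstant ones with constant trace were found recently~\cite{Ziener}.

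To our knowledge, two basic questions have remained open. First, is non-uniqueness for LLG exceptional or typical? Second, how much information is lost without the exact energy inequality? The second question arises because convergence proofs may need additional assumptions for this inequality. For the coupling with eddy currents (ELLG), for instance, \cite[Theorem~9]{DPPRS} obtains the variational formulation unconditionally, but the energy inequality only under a CFL condition.

\subsection{Contributions of the present work}
We answer both questions for arbitrary bounded Lipschitz domains, arbitrary positive damping, and general lower-order terms. No symmetry is assumed.

$\bullet$ Every finite-energy solution can be made to branch into a continuum of solutions, at any time and at an arbitrarily small cost in energy (Theorem~\ref{thm:branch}). Hence, without the exact energy inequality, \emph{no} initial datum has a unique solution.

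$\bullet$ With the exact energy inequality, the initial data with a continuum of weak solutions contain an \emph{open and dense} subset of the energy space. Moreover, uniqueness implies that the energy equality holds and that the Bloch points are frozen in time. For a suitable applied field, uniqueness fails even for a uniform initial magnetization (Theorem~\ref{thm:main}).

$\bullet$ Branching, generic non-uniqueness, and the necessary conditions for uniqueness carry over to ELLG (Theorem~\ref{thm:ellg}).

The proofs rest on a mechanism that creates a nontrivial structure out of a single point. We insert two antiparallel dipoles of vanishing size and pull their four end points apart. One expects the dipoles to collapse onto line segments and to disappear in the weak limit. We show by an intermediate value argument that, within a suitable one-parameter family, at least one member does not collapse. Dipoles and the distributional Jacobian go back to~\cite{BCL}. The invariance of the latter under outer variations underlies the relaxed energies of~\cite{BBC,BCGS}, and our approximate problem is based on the tangent space formulation of LLG used in~\cite{Alouges}.

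\subsection{Outline}
Sections~\ref{sec:llg} and~\ref{sec:ellg} contain the definitions and the main results for LLG and ELLG, respectively. Section~\ref{sec:flow} introduces a regularized flow in which Bloch points can be pinned or dragged. The three main theorems are proved in Sections~\ref{sec:branch}--\ref{sec:proofellg}.

\subsection{General notation}
We write $\ip{\cdot}{\cdot}_A$ and $\|\cdot\|_A$ for the scalar product and the norm of $L^2(A)$, also for vector-valued functions. The index is omitted for $A=\omega$. We set $\omega_t:=(0,t)\times\omega$ and
\[
E(u;A):=\tfrac12\|\nabla u\|_A^2,\qquad E(u):=E(u;\omega).
\]
The energy space $\MM:=H^1(\omega;\Sp)$ is a complete metric space with respect to the $H^1$-norm. Open balls are denoted by $B_r(x_0)$, and $B_r:=B_r(0)$. The notation $a\lesssim b$ means $a\le Cb$, where the dependencies of $C$ are specified in the respective proof. A \emph{continuum} is a set of cardinality $2^{\aleph_0}$.

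\section{Landau--Lifshitz--Gilbert equation}\label{sec:llg}

\subsection{LLG and weak solutions}
Let $\omega\subset\R^3$ be a bounded Lipschitz domain, $\alpha>0$, $T>0$, and $m^0\in\MM$. With the exchange length scaled to one, we consider
\begin{equation}\label{eq:llg}
\begin{aligned}
\partial_tm&=-m\times(\Delta m+g[m])+\alpha\,m\times\partial_tm&&\text{in }\omega_T,\\
\partial_nm&=0&&\text{on }(0,T)\times\partial\omega,\\
m(0)&=m^0&&\text{in }\omega.
\end{aligned}
\end{equation}
The operator $g:L^2(\omega_T)\to L^2(\omega_T)$ contains the lower-order terms. We suppose that
\begin{align}
&\|g[u]-g[v]\|_{\omega_t}\le C_g\|u-v\|_{\omega_t}&&\text{for all }u,v\in L^2(\omega_T),\ t\in(0,T],\label{eq:G1}\\
&g[u]\in L^\infty(0,T;L^2(\omega))&&\text{for all }u\in H^1(0,T;L^2(\omega)).\label{eq:G2}
\end{align}
In particular, the restriction of $g[u]$ to $\omega_t$ depends only on that of $u$. With the constant $\Gamma:=(\|g[0]\|_{L^\infty(0,T;L^2(\omega))}+C_g|\omega|^{1/2})^2$, it follows that
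\begin{equation}\label{eq:G3}
\|g[u]\|_{\omega_t}^2\le\Gamma t\quad\text{for all $t\in(0,T]$ and all $u$ with }|u|=1.
\end{equation}
The main example is $g[u]=\pi(u)+f$. Here, $\pi$ is a bounded, linear, and self-adjoint operator on $L^2(\omega)$, such as the sum of stray field and uniaxial anisotropy, and $f\in C^1([0,T];L^2(\omega))$ is the applied field. Pointwise Lipschitz nonlinearities like the Slonczewski field may be added.

\begin{definition}\label{def:weak}
Let $0\le t_0\le T$. We call $m$ a \emph{finite-energy solution} on $[0,t_0]$ if
\begin{itemize}
\item[(i)] $m\in H^1(0,t_0;L^2(\omega))\cap L^\infty(0,t_0;H^1(\omega))$ and $|m|=1$ a.e.;
\item[(ii)] $m(0)=m^0$;
\item[(iii)] for all $\varphi\in H^1(\omega_{t_0})$,
\begin{equation}\label{eq:weak}
\int_0^{t_0}\Big(\ip{\alpha\,\partial_tm+m\times\partial_tm-g[m]}{\varphi\times m}+\ip{m\times\nabla m}{\nabla\varphi}\Big)\,dt=0.
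\end{equation}
\end{itemize}
A finite-energy solution on $[0,T]$ is a \emph{weak solution} if, in addition,
\begin{itemize}
\item[(iv)] for almost all $t\in(0,T)$,
\begin{equation}\label{eq:slack}
S_m(t):=E(m^0)-E(m(t))+\int_0^t\Big(\ip{g[m]}{\partial_tm}-\alpha\|\partial_tm\|^2\Big)\,dt'\ \ge\ 0.
\end{equation}
\end{itemize}
\end{definition}

For $t_0=0$, a finite-energy solution is just the datum $m^0$. For $g[u]=\pi(u)+f$, vector identities and the product rule in time show that our weak solutions are exactly those of~\cite[Definition~1]{DPPRS}, which follows~\cite{AS}.

We always use the representative $m\in C([0,t_0];L^2(\omega))$. It takes values in $\MM$ and is weakly continuous in $H^1(\omega)$. The \emph{slack} $S_m$ is therefore upper semicontinuous, and weak solutions satisfy~\eqref{eq:slack} for all $t\in[0,T]$.

\subsection{Bloch points}
For an open set $A\subset\R^3$ and $u\in H^1(A;\Sp)$, let
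\[
D(u):=\big(u\cdot(\partial_2u\times\partial_3u),\ u\cdot(\partial_3u\times\partial_1u),\ u\cdot(\partial_1u\times\partial_2u)\big).
\]
Then $|D(u)|\le\frac12|\nabla u|^2$, and $D$ is continuous from $H^1(A;\Sp)$ to $L^1(A)$. The \emph{charge} of $u$ is the distribution $q(u):=\frac1{4\pi}\diver D(u)$, i.e.,
\[
\ip{q(u)}{\zeta}=-\frac1{4\pi}\int_AD(u)\cdot\nabla\zeta\,dx\quad\text{for }\zeta\in C_c^\infty(A).
\]
If $u$ is locally Lipschitz continuous outside finitely many points $a_i$, then
\begin{equation}\label{eq:BCL}
q(u)=\sum\nolimits_id_i\,\delta_{a_i},
\end{equation}
where $d_i$ is the degree of $u$ on small spheres around $a_i$; see~\cite[Appendix~B]{BCL}. Singularities of nonzero degree are called Bloch points.

\subsection{Main theorems for LLG}
The first theorem states that finite-energy solutions can branch at any time.

\begin{theorem}\label{thm:branch}
Suppose~\eqref{eq:G1}--\eqref{eq:G2}. Let $0\le t_0<T$ and $\delta>0$. Every finite-energy solution $m$ on $[0,t_0]$ has a continuum of extensions to finite-energy solutions $\widehat m$ on $[0,T]$ with
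\[
S_{\widehat m}(t)\ge S_m(t_0)-\delta\quad\text{for all }t\in[t_0,T].
\]
In particular, every $m^0\in\MM$ admits a continuum of finite-energy solutions on $[0,T]$ which violate the energy inequality by at most $\delta$.
\end{theorem}

The second theorem concerns solutions which satisfy the energy inequality exactly.

\begin{theorem}\label{thm:main}
{\rm(i)} Suppose~\eqref{eq:G1}--\eqref{eq:G2}. If~\eqref{eq:llg} does not have a continuum of weak solutions, then every weak solution $m$ satisfies
\[
S_m(t)=0\quad\text{and}\quad q(m(t))=q(m^0)\quad\text{for all }t\in[0,T).
\]

{\rm(ii)} There are open and dense subsets $\UU_1\supseteq\UU_2\supseteq\cdots$ of $\MM$, depending only on $\omega$, with the following property. If $g$ satisfies~\eqref{eq:G1}--\eqref{eq:G2} and $K$ is sufficiently large in terms of $\alpha$, $\Gamma$, and $T$, then every $m^0\in\UU_K$ admits a continuum of weak solutions. For $m^0$ in the dense $G_\delta$-set $\bigcap_K\UU_K$, this holds for all $\alpha$, all $g$, and all $T>0$.

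{\rm(iii)} Let $m^0$ be constant, let $\pi$ be a bounded linear operator on $L^2(\omega)$, and let $0<T_0<T$. Then there exists $f\in C^1([0,T];L^2(\omega))$ such that~\eqref{eq:llg} with $g[u]=\pi(u)+f$ has a smooth solution on $[0,T_0)$ with a continuum of extensions to weak solutions.
\end{theorem}

\begin{remark}
{\rm(i)} Theorem~\ref{thm:branch} shows that the weak-strong uniqueness principle of~\cite{DIP} requires the energy inequality in its exact form. Even the factor $\alpha$ in~\eqref{eq:slack} cannot be replaced by any $\alpha'<\alpha$. Indeed, if a smooth solution is not constant in time on $[0,t_0]$, one may choose $\delta=(\alpha-\alpha')\|\partial_tm\|^2_{\omega_{t_0}}$.

{\rm(ii)} By Theorem~\ref{thm:main}{\rm(i)}, a weak solution in which a Bloch point appears, moves, or disappears is never the only one. Such events are of practical interest, e.g., in vortex core reversal~\cite{Thiaville}.

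{\rm(iii)} The elements of $\UU_K$ have nonzero charge. This is compatible with density, because the closure of the smooth maps in $\MM$ consists only of maps without charge; cf.~\cite{Bethuel}. For smooth data, our non-uniqueness result uses an applied field, and we do not settle the case $g=0$. By Theorem~\ref{thm:branch}, any smooth solution of the planar Neumann problem that loses energy at a blow-up time gives an example with $g=0$ on a cylinder. Blow-up of this kind is proved for the whole plane in~\cite{WZZ}, where the Neumann case is addressed in a remark.

{\rm(iv)} We make no claim about narrower solution classes, such as solutions with a local energy inequality or with an energy inequality between any two times. Neither do we decide which weak solutions are selected by a particular integrator.
\end{remark}

The proof of Theorem~\ref{thm:branch} in Section~\ref{sec:branch} has three parts:
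\begin{itemize}
\item construct a path of maps which cannot be deformed into a path of almost constant maps without raising its energy (Proposition~\ref{prop:seed});
\item insert this path into the datum at a vanishing scale (Lemma~\ref{lem:insert});
\item dilate it to a fixed scale along the regularized flow, with almost no increase of the rescaled energy (Proposition~\ref{prop:two}).
\end{itemize}
Theorem~\ref{thm:main} is then proved in Section~\ref{sec:main}.

\section{Landau--Lifshitz--Gilbert equation with eddy currents}\label{sec:ellg}

\subsection{ELLG and weak solutions}
Let $\Omega\supseteq\omega$ be a bounded Lipschitz domain, $\mu_0>0$, and $\sigma\in L^\infty(\Omega)$ with $\sigma\ge\sigma_0>0$. Functions on $\omega$ are extended by zero. Let $\pi$ and $f$ be as in Section~\ref{sec:llg}, and let $h^0\in H(\operatorname{curl};\Omega)$. A \emph{finite-energy solution of ELLG} is a pair $(m,h)$ with the following properties. The magnetization $m$ satisfies Definition~\ref{def:weak}(i)--(iii) with $g[m]$ replaced by $\pi(m)+f+h$. The field $h$ belongs to $H^1(0,t_0;L^2(\Omega))\cap L^\infty(0,t_0;H(\operatorname{curl};\Omega))$, satisfies $h(0)=h^0$, and, for almost all times, solves
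\begin{equation}\label{eq:eddy}
\mu_0\ip{\partial_t(h+m)}{\zeta}_\Omega+\ip{\sigma^{-1}\nabla\times h}{\nabla\times\zeta}_\Omega=0\quad\text{for all }\zeta\in H(\operatorname{curl};\Omega).
\end{equation}
With $\mathcal E:=E(m)-\frac12\ip{\pi(m)}{m}-\ip fm+\frac12\|h\|_\Omega^2$, the slack is
\[
S_{m,h}(t):=\mathcal E(0)-\mathcal E(t)-\int_0^t\Big(\alpha\|\partial_tm\|^2+\ip{\partial_tf}{m}+\mu_0^{-1}\|\sigma^{-1/2}\nabla\times h\|_\Omega^2\Big)\,dt'.
\]
As in~\cite[Definition~6]{DPPRS}, the pair is a \emph{weak solution} if $t_0=T$ and $S_{m,h}\ge0$ almost everywhere.

\subsection{Main theorem for ELLG}
The coupling does not restore uniqueness.

\begin{theorem}\label{thm:ellg}
Theorem~\ref{thm:branch} and Theorem~\ref{thm:main}{\rm(i)}--{\rm(ii)} hold for ELLG, with $S_{m,h}$ in place of $S_m$ and with the same sets $\UU_K$. The required size of $K$ depends only on $\alpha$, $T$, $|\omega|$, $\pi$, $f$, and an upper bound for $\|h^0\|_\Omega$.
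\end{theorem}

The usual requirement that $h^0+m^0$ be solenoidal may be imposed, but it plays no role in the proof, which is given in Section~\ref{sec:proofellg}.

\section{Regularized tangent plane flow}\label{sec:flow}

In this section, we only use the properties~\eqref{eq:G1} and~\eqref{eq:G3} of $g$. If $u\in H^1(\omega)$ is transported along a vector field $V\in C_c^\infty(\omega;\R^3)$, then $E(u)$ changes at the rate
\[
\TT(u;V):=\int_\omega\Big(\frac12|\nabla u|^2\diver V-\sum_{i,j=1}^3(\partial_iu\cdot\partial_ju)\,\partial_iV_j\Big)\,dx.
\]
For $V(x)=\chi(|x|)\,x$, the integrand is $\frac12\chi|\nabla u|^2+|x|\chi'\,(\frac12|\nabla u|^2-|\partial_ru|^2)$, where $\partial_r$ is the radial derivative. Hence
\begin{equation}\label{eq:radial}
\frac12\int_\omega\big(\chi-|x||\chi'|\big)|\nabla u|^2\,dx\le\TT(u;V)\le\frac12\int_\omega\big(\chi+|x||\chi'|\big)|\nabla u|^2\,dx.
\end{equation}

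Let $\mathcal H:=H^3(\R^3;\R^3)$, and recall that $\mathcal H\subset C^1\cap W^{1,\infty}$. For $0<\eps\le1$, set
\[
b_\eps(w,\varphi):=\sum_{j=0}^3\eps^{2j+2}\ip{\nabla^jw}{\nabla^j\varphi}_{\R^3}\quad\text{for }w,\varphi\in\mathcal H.
\]
Let $X=X(t,x)$ and $Y=Y(x)$ be smooth vector fields which vanish for $x$ outside a compact subset of $\omega$. We always suppose that $X=0$ or $Y=0$. Given $u^0\in\MM$, we seek an angular velocity $w\in L^2(0,T;\mathcal H)$ and a scalar $a\in L^2(0,T)$. They determine a matrix field $Q$, diffeomorphisms $\Psi_t$ of $\R^3$ which map $\omega$ onto itself, and a magnetization $u$ by
\begin{gather*}
\partial_tQ=w\times Q,\quad Q(0)=I,\qquad
\partial_t\Psi_t=(X+aY)\circ\Psi_t,\quad\Psi_0=\mathrm{id},\\
u(t):=(Q(t)u^0)\circ\Psi_t^{-1}.
\end{gather*}
The cross product acts columnwise. Thus $Q(t,x)\in SO(3)$ and $u(t)\in\MM$. With the notation $\varphi^\sharp:=\varphi\circ\Psi_t^{-1}$, we have
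\begin{equation}\label{eq:ut}
\partial_tu=w^\sharp\times u-(X+aY)\cdot\nabla u.
\end{equation}
Abbreviate
\[
F:=\alpha\,\partial_tu+u\times\partial_tu-g[u],\qquad P(V):=\TT(u;V)-\ip F{V\cdot\nabla u}.
\]
The \emph{regularized flow} is defined by the requirement that, for almost all $t$,
\begin{subequations}\label{eq:flow}
\begin{align}
b_\eps(w,\varphi)+\ip F{\varphi^\sharp\times u}+\ip{u\times\nabla u}{\nabla\varphi^\sharp}&=0\quad\text{for all }\varphi\in\mathcal H,\label{eq:flow1}\\
a+P(Y)&=0.\label{eq:flow2}
\end{align}
\end{subequations}
The Bloch points of $u^0$ are carried along by $\Psi_t$. If $Y=0$, then $a=0$, and they are dragged with the prescribed velocity $X$. If $X=0$, they slide along $Y$ subject to the friction law~\eqref{eq:flow2}.

\begin{lemma}\label{lem:flow}
{\rm(i)} Problem~\eqref{eq:flow} has a unique solution. For all $t\in[0,T]$, it satisfies
\begin{equation}\label{eq:energy}
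E(u(t))+\int_0^t\big(\alpha\|\partial_tu\|^2+b_\eps(w,w)+a^2\big)\,dt'
=E(u^0)+\int_0^t\big(\ip{g[u]}{\partial_tu}+P(X)\big)\,dt'.
\end{equation}
The left-hand side is bounded in terms of $\alpha$, $\Gamma$, $T$, $X$, and an upper bound for $E(u^0)$.

{\rm(ii)} It holds that $q(Q(t)u^0)=q(u^0)$ for all $t$.

{\rm(iii)} Let $Y=0$, and fix $\eps$ and $X$. If $u_n^0\in\MM$ converges weakly in $H^1(\omega)$ to $u^0$, then the corresponding solutions satisfy $\|Q_n(t)-Q(t)\|_{H^3(\R^3)}\to0$ for all $t$.
\end{lemma}

\begin{proof}
The proof consists of four steps.

\textbf{Step 1.} We prove local existence and uniqueness. Let $\theta(t):=\int_0^ta\,dt'$. Then $\Psi_t$ is a given smooth function of $t$ (if $Y=0$) or of $\theta(t)$ (if $X=0$). Fix $t$, $\theta$, $Q\in I+H^3(\R^3;\R^{3\times3})$, and a value $G\in L^2(\omega)$ of $g[u](t)$. After insertion of~\eqref{eq:ut}, problem~\eqref{eq:flow} is linear in $(w,a)\in\mathcal H\times\R$. With $\ell(w,a):=w^\sharp\times u-a\,Y\cdot\nabla u$, its bilinear form reads
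\[
b_\eps(w,\varphi)+ac+\ip{\alpha\,\ell(w,a)+u\times\ell(w,a)}{\ell(\varphi,c)}.
\]
On the diagonal, this is at least $b_\eps(w,w)+a^2$. By the Lax--Milgram theorem,
\[
(w,a)=A(t,Q,\theta)+B(t,Q,\theta)\,G
\]
with bounded linear operators $B(t,Q,\theta)$. After the substitution $x=\Psi_t(y)$, the coefficients of the linear problem are polynomials in $v:=Qu^0$ and $\nabla v$ which depend smoothly on $(t,\theta)$. Terms quadratic in $\nabla v$ occur only in~\eqref{eq:flow2}. The map $Q\mapsto v$ is Lipschitz continuous from $I+H^3$ to $H^1(\omega)\cap L^\infty(\omega)$. Hence $A$ and $B$ are continuous in $t$, and they are bounded and Lipschitz continuous in $(Q,\theta)$ on bounded sets. These bounds are uniform for bounded $E(u^0)$. Since $u^0\in H^1(\omega)$, the map $(Q,\theta)\mapsto u\in L^2(\omega)$ is Lipschitz continuous on bounded sets as well. In view of~\eqref{eq:G1}, Picard iteration gives a unique local solution $(Q,\theta)$. It can be continued as long as it stays bounded.

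\textbf{Step 2.} We derive a weighted energy identity. Let $\phi\ge0$ be smooth and bounded with bounded derivatives. Suppose that $\phi=1$ and $\nabla\phi=0$ on the supports of $X(t)$ and $Y$. With $\eta:=w^\sharp\times u$, the substitution $x=\Psi_t(y)$ shows that
\[
\frac{d}{dt}\,\frac12\int_\omega\phi|\nabla u|^2\,dx=\ip{\phi\nabla u}{\nabla\eta}+\TT(u;X+aY).
\]
We test~\eqref{eq:flow1} with $\varphi=(\phi\circ\Psi_t)\,w$. Then $\varphi^\sharp\times u=\phi\eta$ and $\ip{u\times\nabla u}{\nabla\varphi^\sharp}=\ip{\nabla u}{\nabla(\phi\eta)}$. By~\eqref{eq:ut}, we have $\phi\eta=\phi\,\partial_tu+(X+aY)\cdot\nabla u$, and $\eta=\partial_tu$ wherever $\nabla\phi\ne0$. Together with $aP(Y)=-a^2$, this gives
\begin{equation}\label{eq:weighted}
\begin{split}
&\frac{d}{dt}\,\frac12\int_\omega\phi|\nabla u|^2\,dx+\alpha\int_\omega\phi|\partial_tu|^2\,dx+b_\eps\big(w,(\phi\circ\Psi_t)w\big)+a^2\\
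&\qquad=\ip{g[u]}{\phi\,\partial_tu}-\ip{\nabla\phi\cdot\nabla u}{\partial_tu}+P(X).
\end{split}
\end{equation}
For $\phi\equiv1$, we obtain~\eqref{eq:energy}. Since $|P(X)|\lesssim E(u)+(\|\partial_tu\|+\|g[u]\|)E(u)^{1/2}$, the bound in (i) follows from~\eqref{eq:G3} and the inequalities of Young and Gronwall. It controls $w$ in $L^2(0,t;\mathcal H)$ for fixed $\eps$, and $a$ in $L^2(0,t)$. As $H^3(\R^3)$ is an algebra, $(Q,\theta)$ stays bounded. This proves (i).

\textbf{Step 3.} The map $v=Qu^0$ satisfies $\partial_tv=w\times v$ and $|v|=1$. Since the determinant is invariant under rotations,
\begin{align*}
\partial_t\det(v,\partial_iv,\partial_jv)&=\det(v,\partial_iw\times v,\partial_jv)+\det(v,\partial_iv,\partial_jw\times v)\\
&=\partial_iw\cdot\partial_jv-\partial_jw\cdot\partial_iv.
\end{align*}
Thus $\partial_tD(v)=\sum_{k=1}^3\nabla w_k\times\nabla v_k$, which is divergence-free in the sense of distributions. This proves (ii).

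\textbf{Step 4.} In the situation of (iii), the data $u_n^0$ are bounded by one and converge in $L^2(\omega)$. Fix $(t,Q,G)$. The coefficients of the bilinear forms from Step~1 converge in $L^1(\omega)$, so that the forms converge in norm. On the right-hand sides, the coefficients of $\varphi$ and $\nabla\varphi$ are affine in $\nabla u_n^0$ and converge weakly in $L^2(\omega)$. Since the restriction $\mathcal H\to H^1(\omega)$ is compact, the right-hand sides converge in $\mathcal H^*$. Hence $A_n+B_nG\to A+BG$ in $\mathcal H$. By dominated convergence, this convergence holds in $L^1(0,T;\mathcal H)$ along the solution $(Q,g[u])$ which belongs to $u^0$. By (i), the functions $d_n(t):=\|Q_n(t)-Q(t)\|_{H^3}$ are uniformly bounded. The uniform Lipschitz bounds from Step~1 therefore give
\[
d_n(t)\lesssim o(1)+\int_0^t\Big((1+\|g[u]\|)\,d_n+\|g[u_n]-g[u]\|\Big)\,dt'.
\]
Moreover, $\|u_n-u\|\lesssim d_n+\|u_n^0-u^0\|$. With~\eqref{eq:G1} and~\eqref{eq:G3}, we get $d_n(t)^2\lesssim o(1)+\int_0^td_n^2\,dt'$. The Gronwall lemma proves (iii).
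\end{proof}

Fix $\phi\in C^\infty(\R^3)$ with bounded derivatives such that $0<\phi\le1$, $\phi=1$ on $B_1$, and $|\nabla\phi(x)|\lesssim\phi(x)\lesssim e^{-|x|}$. For a given center $x_0$ and $R>0$, set
\[
\phi_R(x):=\phi\Big(\frac{x-x_0}R\Big),\qquad E_R(u):=\frac12\int_\omega\phi_R|\nabla u|^2\,dx.
\]

\begin{lemma}\label{lem:local}
If $Y$ and $X(t')$ are supported in $B_R(x_0)$ for all $t'\le t$, then
\begin{equation}\label{eq:local}
\begin{split}
&E_R(u(t))+\frac\alpha2\int_0^t\!\!\int_\omega\phi_R|\partial_tu|^2\,dx\,dt'\\
&\quad\le e^{Ct/R^2}\Big[E_R(u^0)+C\Gamma t+C'\eps+\int_0^t\big(\max\{\TT(u;X),0\}+C\|X\cdot\nabla u\|^2\big)\,dt'\Big].
\end{split}
\end{equation}
Here, $C$ depends only on $\alpha$. The constant $C'$ depends only on $\alpha$, $\Gamma$, $T$, $X$, $Y$, an upper bound for $E(u^0)$, and a lower bound for $R$.
\end{lemma}

\begin{proof}
We use~\eqref{eq:weighted} with the weight $\phi_R$. By Lemma~\ref{lem:flow}(i), $\theta$ is bounded independently of $\eps$. Hence the same holds for the derivatives of $\phi_R\circ\Psi_t$. The Leibniz rule gives
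\[
-b_\eps\big(w,(\phi_R\circ\Psi_t)w\big)\lesssim\sum_{0\le i<j\le3}\eps^{2j+2}\|\nabla^jw\|_{\R^3}\|\nabla^iw\|_{\R^3}\lesssim\eps\,b_\eps(w,w).
\]
The time integral of this term is at most $C'\eps$. Recall that $|\nabla\phi_R|\lesssim\phi_R/R$ and that $\phi_R=1$ on the support of $X$. By the Young inequality, the right-hand side of~\eqref{eq:weighted} is at most
\[
\frac\alpha2\int_\omega\phi_R|\partial_tu|^2\,dx+\frac C{R^2}E_R(u)+C\|g[u]\|^2+\TT(u;X)+C\|X\cdot\nabla u\|^2.
\]
The claim follows from~\eqref{eq:G3} and the Gronwall lemma.
\end{proof}

The next lemma shows that the vector fields $X$ and $Y$ leave no trace in the limit equation. They only affect the energy balance.

\begin{lemma}\label{lem:limit}
{\rm(i)} Consider a sequence of regularized flows with parameters $\eps_n$, $X_n$, $Y_n$ and with data $u_n^0\to m^0$ in $H^1(\omega)$. Suppose that, for some $\delta\ge0$,
\begin{equation}\label{eq:limitass}
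\sup_{n,t}\int_0^tP_n(X_n)\,dt'\le\delta
\quad\text{and}\quad
\eps_n\sup_t\big(1+\|\Psi_{n,t}-\mathrm{id}\|_{C^3}\big)^3\to0.
\end{equation}
Then a subsequence of $u_n$ converges in $C([0,T];L^2(\omega))$ to a finite-energy solution $m$. Along this subsequence,
\begin{equation}\label{eq:limit}
S_m(t)\ge-\delta+\limsup_{n\to\infty}\Big(E\big(u_n(t)-m(t)\big)+\int_0^ta_n^2\,dt'\Big)\quad\text{for all }t\in[0,T].
\end{equation}

{\rm(ii)} Every $m^0\in\MM$ admits a weak solution $m$ such that $q(m(t))=q(m^0)$ for all $t$ with $S_m(t)=0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:G3} and~\eqref{eq:limitass}, the left-hand side of~\eqref{eq:energy} is bounded uniformly in $n$ and $t$. By the Arzel\`a--Ascoli theorem, a subsequence satisfies $u_n\to m$ in $C([0,T];L^2(\omega))$. It follows that $\partial_tu_n\rightharpoonup\partial_tm$ and $\nabla u_n\rightharpoonup\nabla m$ in $L^2(\omega_T)$, and that $u_n(t)\rightharpoonup m(t)$ in $H^1(\omega)$ for every $t$. By~\eqref{eq:G1}, we have $g[u_n]\to g[m]$ in $L^2(\omega_T)$.

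Let $\varphi\in C_c^\infty([0,T]\times\R^3)$. We test~\eqref{eq:flow1} with $\varphi(t)\circ\Psi_{n,t}$ and integrate in time. The first term is bounded by $\eps_n\int_0^Tb_{\eps_n}(w_n,w_n)^{1/2}\|\varphi\circ\Psi_{n,t}\|_{H^3}\,dt$, which tends to zero by~\eqref{eq:limitass}. Each of the other terms pairs a weakly and a strongly convergent sequence in $L^2(\omega_T)$. This proves~\eqref{eq:weak} for smooth $\varphi$, and by density for all $\varphi$. Finally, \eqref{eq:limit} follows from~\eqref{eq:energy}, the weak lower semicontinuity of $\|\partial_tu_n\|_{\omega_t}$, and
\[
E(u_n(t))=E(m(t))+E(u_n(t)-m(t))+o(1).
\]

For (ii), apply (i) with $u_n^0=m^0$, $X_n=Y_n=0$, and $\delta=0$. If $S_m(t)=0$, then~\eqref{eq:limit} gives $u_n(t)\to m(t)$ in $H^1(\omega)$. By Lemma~\ref{lem:flow}(ii), $q(m(t))=\lim_nq(u_n(t))=q(m^0)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:branch} (Branching of finite-energy solutions)}\label{sec:branch}

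We begin with a known concentration property of the planar Jacobian; cf.~\cite{Lions}. A short proof is included for completeness.

\begin{lemma}\label{lem:planar}
Let $A\subset\R^2$ be a disk, and let $\zeta$ be Lipschitz continuous with $\zeta=0$ on $\partial A$. Suppose that $v_n\in H^1(A;\Sp)$ converges in $L^2(A)$ to a constant $c$ and that $\limsup_nE(v_n;A)<4\pi$. Then $\int_A\zeta\,v_n\cdot(\partial_1v_n\times\partial_2v_n)\,dx\to0$.
\end{lemma}

\begin{proof}
Since $C^\infty(\overline A;\Sp)$ is dense in $H^1(A;\Sp)$ by~\cite{SU}, we may assume that $v_n$ is smooth. The area of its image is at most $E(v_n;A)$. Hence there is $r_0>0$ such that, for large $n$, the set $O_n:=\{p\in\Sp\setminus v_n(\overline A):|p-c|\ge r_0\}$ has area at least $r_0$.

On $\Sp\setminus\{p\}$, the area form has the smooth primitive $(1-\cos\vartheta)\,d\psi$, where $(\vartheta,\psi)$ are polar coordinates centered at $-p$. Its norm at $y$ is at most $2/|y-p|$. For $|p-c|\ge r_0$, we subtract the differential of a linear function and obtain a primitive $\beta_p$ with $\beta_p(c)=0$. Then $|\beta_p(y)|\lesssim|y-c|/|y-p|$, with a constant that depends only on $r_0$. For $p\in O_n$, the Stokes theorem gives
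\[
\Big|\int_A\zeta\,v_n\cdot(\partial_1v_n\times\partial_2v_n)\,dx\Big|=\Big|\int_Ad\zeta\wedge v_n^*\beta_p\Big|\lesssim\int_A|\nabla v_n|\,\frac{|v_n-c|}{|v_n-p|}\,dx.
\]
We average over $p\in O_n$. Since $\int_{\Sp}|y-p|^{-1}dp=4\pi$ for $y\in\Sp$, the left-hand side is $\lesssim\|\nabla v_n\|_A\|v_n-c\|_A\to0$.
\end{proof}

For a bounded domain $Z$ and $U\in L^2(Z)$, let $\osc(U):=\min_{c\in\R^3}\|U-c\|_Z$. We write $x=(z,x_3)$ with $z=x_1+ix_2$. Fix $e\in\Sp$, and let $\Sigma:\mathbb C\cup\{\infty\}\to\Sp$ be an inverse stereographic projection with $\Sigma(0)=e$. It pulls the metric of $\Sp$ back to $4|d\xi|^2/(1+|\xi|^2)^2$.

\begin{proposition}\label{prop:seed}
There exist an open cylinder $Z$ with $\overline Z\subset B_1$, a constant $c_0>0$, and maps $\gamma_s\in H^1_{\rm loc}(\R^3;\Sp)$, $s\in[0,1]$, with $\gamma_s=e$ outside $Z$, such that the following holds.

{\rm(i)} We have $\gamma_0\equiv e$, $\sup_sE(\gamma_s;Z)<\infty$, and $q(\gamma_1)\ne0$ in $Z$. The maps $s\mapsto\gamma_s$ and $s\mapsto\partial_3\gamma_s$ are continuous from $[0,1]$ to $L^2(Z)$.

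{\rm(ii)} Let $U_s\in H^1(Z;\Sp)$, $s\in[0,1]$, be such that $s\mapsto\|\partial_3U_s\|_Z$ is continuous and
\[
q(U_s)=q(\gamma_s)\ \text{ in }Z,\qquad E(U_s;Z)\le E(\gamma_s;Z)+c_0\qquad\text{for all }s.
\]
Then $\osc(U_s)\ge c_0$ for some $s$.
\end{proposition}

\begin{proof}
A dilation changes only the value of $c_0$, so we may disregard the requirement $\overline Z\subset B_1$. We abbreviate $\Lambda(U):=\|\partial_3U\|_Z^2$ and proceed in five steps.

\textbf{Step 1.} We construct a planar pair of opposite bubbles with energy below $8\pi$. Let
\[
\xi_0(z):=\frac1{|x_1|-1+ix_2}.
\]
This function maps each of the half-planes $\{\pm x_1>0\}$ bijectively and (anti-)conformally onto the complement of the disk $\{|\xi+\frac12|\le\frac12\}$ in $\mathbb C\cup\{\infty\}$. For such maps, the energy equals the area of the image. Hence
\[
E\big(\Sigma(\lambda\xi_0);\R^2\big)=8\pi-2\pi\lambda^2+o(\lambda^2)\quad\text{as }\lambda\downarrow0.
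\]
For $\rho\ge2$, let $\chi$ be a smooth cut-off function with $\chi=1$ for $|z|\le\rho$, $\chi=0$ for $|z|\ge2\rho$, and $|\nabla\chi|\le2/\rho$. Set $v_\lambda:=\Sigma(\lambda\chi\xi_0)$ for $\lambda>0$ and $v_0:\equiv e$. For $|z|\ge\rho$, we have $|\nabla(\chi\xi_0)|\lesssim\rho^{-2}$. Thus the cut-off increases the energy by at most $C\lambda^2\rho^{-2}$. We fix $\rho$ large and then $\lambda_0\in(0,1]$ small, so that
\begin{equation}\label{eq:pair}
E(v_\lambda;\R^2)\le8\pi-\lambda^2\quad\text{for }0\le\lambda\le\lambda_0.
\end{equation}
Since $\xi_0$ is locally integrable, we also have
\begin{equation}\label{eq:dlambda}
\|\partial_\lambda v_\lambda\|_{\R^2}^2=\int_{\R^2}\frac{4|\chi\xi_0|^2}{(1+\lambda^2|\chi\xi_0|^2)^2}\,dz\le\frac2\lambda\int_{\R^2}|\chi\xi_0|\,dz\lesssim\frac1\lambda.
\end{equation}

\textbf{Step 2.} Let $p(y):=\lambda_0\sin^2(\pi y)$ for $0\le y\le1$ and $p(y):=0$ otherwise. For $L\ge1$, set
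\[
\gamma_s(z,x_3):=v_{s\,p(x_3/L)}(z),\qquad Z:=\{|z|<2\rho\}\times(-L,L).
\]
Since $(p')^2\lesssim p$, the estimates~\eqref{eq:pair}--\eqref{eq:dlambda} give
\[
\Lambda(\gamma_s)\le C_1s/L,\qquad E(\gamma_s;Z)\le8\pi L-c_1s^2L+C_1s/L,
\]
where $c_1:=\int_0^1p^2\,dy$ and $C_1$ are independent of $s$ and $L$. Let $\kappa:=c_1/(16\pi)<1/2$. Note that $-c_1s^2L+C_1s/L\le C_1^2/(4c_1L^3)$. We can therefore fix $L$ so large that
\begin{equation}\label{eq:path}
\sup_sE(\gamma_s;Z)\le8\pi L+\frac{\kappa^2}{8L}
\quad\text{and}\quad
E(\gamma_1;Z)\le8\pi L(1-\kappa)-1.
\end{equation}
The map $\gamma_s$ is locally Lipschitz continuous outside the four points $(\pm1,0,0)$ and $(\pm1,0,L)$. It has finite energy and hence belongs to $H^1_{\rm loc}(\R^3)$. Let $s>0$. On a small sphere around $(\pm1,0,0)$, the value $\Sigma(\infty)$ has exactly one preimage, and near this preimage $\gamma_s$ restricts to a local diffeomorphism. By~\eqref{eq:BCL},
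\begin{equation}\label{eq:charge}
q(\gamma_s)=d_+\delta_{(1,0,0)}+d_-\delta_{(-1,0,0)}\ \text{ in }Z,\quad\text{where }|d_\pm|=1.
\end{equation}
For $s>0$, the map $\gamma_s$ is the composition of $\gamma_1$ with the M\"obius transformation $\Sigma(\xi)\mapsto\Sigma(s\xi)$, which depends smoothly on $s$. This gives the continuity in (i) for $s>0$. At $s=0$, it follows from dominated convergence and $\Lambda(\gamma_s)\le C_1s/L$. This proves (i).

\textbf{Step 3.} Let $U\in H^1(Z;\Sp)$ have a charge of the form~\eqref{eq:charge}, and suppose that
\begin{equation}\label{eq:class}
E(U;Z)\le8\pi L+\frac{\kappa^2}{4L},\qquad\Lambda(U)\le\frac{\kappa^2}L.
\end{equation}
Let $A_\pm:=\{|z\mp1|<1\}$ and $\zeta_\pm(z):=\max\{1-|z\mp1|,0\}$. Consider the fluxes
\[
J_\pm(x_3):=\frac1{4\pi}\int_{A_\pm}\zeta_\pm\,D_3(U)(z,x_3)\,dz.
\]
We test~\eqref{eq:charge} with the Lipschitz functions $\zeta_\pm(z)\psi(x_3)$, where $\psi\in C_c^\infty(-L,L)$. This yields, in the sense of distributions,
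\[
J_\pm'=d_\pm\delta_0+\frac1{4\pi}\int_{A_\pm}(D_1(U),D_2(U))\cdot\nabla\zeta_\pm\,dz.
\]
We have $|(D_1(U),D_2(U))|\le|\partial_3U||\nabla U|$ and $\|\nabla U\|_Z^2\le18\pi L$. Hence the $L^1(-L,L)$-norm of the last term is at most $(18\pi L\,\Lambda(U))^{1/2}/(4\pi)\le\kappa$. Consequently,
\begin{equation}\label{eq:flux}
|J_\pm(x_3)|+|J_\pm(-x_3)|\ge1-\kappa\quad\text{for almost all }x_3\in(0,L).
\end{equation}
Let $e_\pm(x_3):=E(U(\cdot,x_3);A_\pm)+E(U(\cdot,-x_3);A_\pm)$ be the sum of the planar energies of the two slices. Since $A_+$ and $A_-$ are disjoint,
\begin{equation}\label{eq:slices}
E(U;Z)\ge\int_0^L(e_++e_-)\,dx_3+\frac12\Lambda(U).
\end{equation}
By~\eqref{eq:flux}, we have $e_\pm\ge4\pi(1-\kappa)$ almost everywhere. Thus
\begin{equation}\label{eq:lower}
E(U;Z)\ge8\pi L(1-\kappa).
\end{equation}

\textbf{Step 4.} We claim that there is $c_2>0$ such that $\osc(U)\ge c_2$ for all $U$ as in Step~3 with $\Lambda(U)=\kappa^2/L$. Otherwise, there are such maps $U^n$ which converge in $L^2(Z)$ to a constant. After passing to a subsequence, they converge in $L^2$ on almost every slice. For almost all $x_3\in(0,L)$, it follows that $\liminf_ne^n_\pm(x_3)\ge4\pi$. Indeed, if this failed, Lemma~\ref{lem:planar} would give $J^n_\pm(x_3)\to0$ and $J_\pm^n(-x_3)\to0$ along a subsequence, in contradiction to~\eqref{eq:flux}. The Fatou lemma and~\eqref{eq:slices} now yield
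\[
\liminf_{n\to\infty}E(U^n;Z)\ge8\pi L+\frac{\kappa^2}{2L}.
\]
This contradicts~\eqref{eq:class}.

\textbf{Step 5.} Let $c_0:=\min\{c_2,\kappa^2/(8L)\}$, and let $U_s$ be as in (ii). By~\eqref{eq:path}, all $U_s$ satisfy the first inequality in~\eqref{eq:class}. We have $\Lambda(U_0)\le2c_0<\kappa^2/L$. Moreover, $U_1$ violates~\eqref{eq:lower}, so that $\Lambda(U_1)>\kappa^2/L$. Hence $\Lambda(U_s)=\kappa^2/L$ for some $s\in(0,1)$, and Step~4 proves (ii).
\end{proof}

Let $m^0\in\MM$. By the Lebesgue differentiation theorem, almost every $x_0\in\omega$ satisfies
\begin{equation}\label{eq:good}
M:=\sup_{r>0}r^{-3}E(m^0;B_r(x_0)\cap\omega)<\infty.
\end{equation}

\begin{lemma}\label{lem:insert}
Suppose~\eqref{eq:good} and $\overline{B_{2r}(x_0)}\subset\omega$. Then there are $O\in SO(3)$ and maps $m^0_{r,s}\in\MM$, $s\in[0,1]$, which equal $O\gamma_s((\cdot-x_0)/r)$ in $B_r(x_0)$, are independent of $s$ outside $B_r(x_0)$, and equal $m^0$ outside $B_{2r}(x_0)$. With a universal constant $C$, they satisfy
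\begin{equation}\label{eq:insert}
E_R(m^0_{r,s})\le r\,E(\gamma_s;Z)+CMR^3\quad\text{for all }R\ge r.
\end{equation}
Moreover, $m^0_{r,s}\to m^0$ in $H^1(\omega)$ as $r\to0$, uniformly in $s$.
\end{lemma}

\begin{proof}
We may assume that $x_0=0$. Let $c\in\Sp$ be a point closest to the mean value of $m^0$ over $B_{2r}$. By the Poincar\'e inequality, $\|m^0-c\|_{B_{2r}}^2\lesssim Mr^5$. On the shell $A:=B_{2r}\setminus\overline{B_r}$, the map $v:=c+(|x|/r-1)(m^0-c)$ thus satisfies $E(v;A)\lesssim Mr^3$. We use the following extension result~\cite[Lemma~A.1]{HKL}: if $v\in H^1(A;\R^3)$ has an $\Sp$-valued trace, then there is $\widetilde v\in H^1(A;\Sp)$ with the same trace and $E(\widetilde v;A)\le CE(v;A)$. By scaling, $C$ is independent of $r$. We choose $O$ with $Oe=c$ and set $m^0_{r,s}:=\widetilde v$ on $A$. The exponential decay of $\phi$ and~\eqref{eq:good} give $E_R(m^0)\lesssim MR^3$, and~\eqref{eq:insert} follows. The last assertion holds since $E(m^0_{r,s};B_{2r})\lesssim r+Mr^3$.
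\end{proof}

\begin{proposition}\label{prop:two}
Suppose~\eqref{eq:G1} and~\eqref{eq:G3}. For all $m^0\in\MM$ and $\delta\in(0,T)$, there exist $t_1\in(0,\delta]$ and two finite-energy solutions $m^\pm$ on $[0,t_1]$ with $S_{m^\pm}\ge-\delta$ and $m^+(t_1)\ne m^-(t_1)$.
\end{proposition}

\begin{proof}
We may assume that~\eqref{eq:good} holds at $x_0=0\in\omega$. Let $0<\nu\le t_1$, where $t_1$ is small. Unless stated otherwise, constants may depend on $m^0$, $M$, $\alpha$, and $\Gamma$, but not on $t_1$, $\nu$, $\eps$, or $s$. The proof consists of four steps.

\textbf{Step 1.} We define the vector field $X$. For $t\in[0,t_1]$, let
\[
\tau:=t+\nu,\qquad\ell(t):=\tau^{3/4},\qquad\rho(t):=\tau^{5/8},\qquad R(t):=\tau^{1/3}.
\]
For small $t_1$, we have $\ell\le\rho$, $3\rho<R$, and $\overline{B_R}\subset\omega$. Fix smooth functions $j,k$ on $[0,\infty)$ as follows. The function $j$ vanishes on $[0,1]$ and satisfies $0\le j'\le1$ and $j(y)\ge y-2$. The function $k$ is concave and satisfies $k(0)=0$, $0\le k'\le2$, and $k=1$ on $[1,\infty)$. Set
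\[
\chi(t,r):=1-k\Big(\frac\ell\rho\,j\Big(\frac r\ell\Big)\Big),\qquad X(t,x):=\frac{\ell'}\ell\,\chi(t,|x|)\,x,\qquad Y:=0.
\]
Then $\chi=1$ for $r\le\ell$ and $\chi=0$ for $r\ge3\rho$. In particular,
\begin{equation}\label{eq:dilation}
\Psi_t(x)=\frac{\ell(t)}{\ell(0)}\,x\quad\text{for }|x|\le\ell(0),\qquad\text{and}\qquad|X|\le3\tau^{-3/8}.
\end{equation}
Let $y:=(\ell/\rho)\,j(r/\ell)$. Since $k$ is concave,
\[
r|\partial_r\chi|\le k'(y)\,\frac r\rho\le k'(y)\Big(y+\frac{2\ell}\rho\Big)\le k(y)+\frac{4\ell}\rho=1-\chi+4\tau^{1/8}.
\]
Together with~\eqref{eq:radial} and $\ell'/\ell=3/(4\tau)$, this shows, for all $u\in\MM$, that
\begin{equation}\label{eq:work}
\TT(u;X)\le\frac{\ell'}\ell\,(1+4\tau^{1/8})\,E(u;B_R),\qquad
\|X\cdot\nabla u\|^2\lesssim\frac{\ell'}\ell\,\tau^{1/4}E(u;B_R).
\end{equation}

\textbf{Step 2.} Let $u_s$ be the regularized flow on $[0,t_1]$ with datum $m^0_{\ell(0),s}$. We show that its rescaled local energy hardly grows. For fixed $\nu$ and $t_1$, the constant $C'$ in Lemma~\ref{lem:local} is uniform in $s$ and in $R\ge R(0)$. We choose $\eps=\eps(\nu,t_1)$ so small that
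\begin{equation}\label{eq:epschoice}
C'\eps\le\nu\quad\text{and}\quad\eps\sup_t\big(1+\|\Psi_t-\mathrm{id}\|_{C^3}\big)^3\le\nu.
\end{equation}
Let $N(t):=E(u_s(t);B_{R(t)})$. For each $t$, we apply Lemma~\ref{lem:local} on $[0,t]$ with the fixed radius $R(t)$. Note that $t/R(t)^2\le\tau^{1/3}$ and $R(t)^3=\tau$. With~\eqref{eq:insert} and~\eqref{eq:work}, we obtain $N\le(1+C\tau^{1/3})\overline N$, where
\[
\overline N(t):=\ell(0)E(\gamma_s;Z)+C\,(t+\nu)+\int_0^t\frac{\ell'}\ell\,(1+C\tau^{1/8})\,N\,dt'.
\]
It follows that $\overline N{}'\le C+(\ell'/\ell)(1+C\tau^{1/8})\overline N$ with a larger constant $C$. Hence
\[
(\overline N/\ell)'\le C\tau^{-3/4}+C\tau^{-7/8}\,\overline N/\ell,\qquad\overline N(0)/\ell(0)\le E(\gamma_s;Z)+C\nu^{1/4}.
\]
Both powers of $\tau$ are integrable at zero. The Gronwall lemma therefore yields
\begin{equation}\label{eq:rescaled}
N(t)\le\ell(t)\big(E(\gamma_s;Z)+C\tau^{1/8}\big)\quad\text{for all }t\in[0,t_1],\ s\in[0,1].
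\end{equation}

\textbf{Step 3.} We bound the energy supplied by $X$. By~\eqref{eq:work} and~\eqref{eq:rescaled}, we have $\TT(u_s;X)\lesssim\tau^{-1/4}$ and $\|X\cdot\nabla u_s\|\lesssim1$. With~\eqref{eq:G3}, this gives
\[
\int_0^tP(X)\,dt'\lesssim t_1^{1/2}\big(1+\|\partial_tu_s\|_{\omega_t}\big).
\]
Inserting this into~\eqref{eq:energy}, we see that $\|\partial_tu_s\|_{\omega_{t_1}}\lesssim1$. Therefore,
\begin{equation}\label{eq:supply}
\int_0^tP(X)\,dt'\le Ct_1^{1/2}\quad\text{for all }t\in[0,t_1].
\end{equation}

\textbf{Step 4.} By~\eqref{eq:dilation}, the rescaled final states satisfy
\[
U_s(x):=u_s\big(t_1,\ell(t_1)x\big)=Q_s\big(t_1,\ell(0)x\big)\,O\gamma_s(x)\quad\text{for }x\in B_1.
\]
Lemma~\ref{lem:flow}(ii) shows that $q(U_s)=q(\gamma_s)$ in $Z$. The data $m^0_{\ell(0),s}$ depend weakly continuously on $s\in[0,1]$. By Lemma~\ref{lem:flow}(iii), $s\mapsto Q_s(t_1)$ is continuous with values in $W^{1,\infty}$. With Proposition~\ref{prop:seed}(i) and the product rule, we see that $s\mapsto\partial_3U_s\in L^2(Z)$ is continuous on $[0,1]$. Finally, \eqref{eq:rescaled} gives $E(U_s;Z)\le E(\gamma_s;Z)+Ct_1^{1/8}$. In particular, the Poincar\'e inequality yields $\osc(U_0)\le Ct_1^{1/16}$.

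We now fix $t_1\le\delta$ so small that
\[
Ct_1^{1/8}\le c_0,\qquad Ct_1^{1/16}\le c_0/2,\qquad Ct_1^{1/2}\le\delta.
\]
For every $\nu$, Proposition~\ref{prop:seed}(ii) provides $s(\nu)$ with $\osc(U_{s(\nu)})\ge c_0$. Let $\nu\to0$. By Lemma~\ref{lem:insert}, \eqref{eq:epschoice}, and~\eqref{eq:supply}, Lemma~\ref{lem:limit}(i) applies to $u_{s(\nu)}$ as well as to $u_0$. We obtain finite-energy solutions $m^+$ and $m^-$ with datum $m^0$ and $S_{m^\pm}\ge-\delta$. The convergence in $L^2(\omega)$ at time $t_1$ shows that
\[
\osc\big(m^+(t_1,t_1^{3/4}\,\cdot)\big)\ge c_0,\qquad\osc\big(m^-(t_1,t_1^{3/4}\,\cdot)\big)\le c_0/2.
\]
Hence $m^+(t_1)\ne m^-(t_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
\textbf{Step 1.} We explain how to restart a solution. Let $m$ be a finite-energy solution on $[0,t_0]$ with $t_0<T$. For $u\in L^2(\omega_{T-t_0})$, let $m\oplus u$ be the function which equals $m$ up to time $t_0$ and $u(\cdot-t_0)$ afterwards. Define $\widetilde g[u](t):=g[m\oplus u](t_0+t)$. This operator satisfies~\eqref{eq:G1}. By~\eqref{eq:G2}, it maps the time-independent function $m(t_0)$ into $L^\infty(0,T-t_0;L^2(\omega))$. Hence it also satisfies~\eqref{eq:G3} with a new constant. Let $\widetilde m$ be a finite-energy solution for $\widetilde g$ with datum $m(t_0)$. Since~\eqref{eq:weak} contains no time derivative of $\varphi$, the function $m\oplus\widetilde m$ is a finite-energy solution for $g$. It satisfies
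\begin{equation}\label{eq:add}
S_{m\oplus\widetilde m}(t_0+t)=S_m(t_0)+S_{\widetilde m}(t).
\end{equation}
Thus Lemma~\ref{lem:limit}(ii) and Proposition~\ref{prop:two} can be used to extend $m$.

\textbf{Step 2.} We may assume that $\delta<T-t_0$. Starting from $m$, we build a binary tree. Each solution of generation $n-1$ is extended in two ways by Proposition~\ref{prop:two}, with $2^{-n}\delta$ in place of $\delta$. Every infinite path in the tree defines a function $\widehat m$ on an interval $[0,t_\infty)$ with $t_\infty\le t_0+\delta<T$. By~\eqref{eq:add}, we have $S_{\widehat m}\ge S_m(t_0)-\delta$ on $[t_0,t_\infty)$. Together with~\eqref{eq:G3}, this bounds $E(\widehat m(t))+\|\partial_t\widehat m\|_{\omega_t}^2$ uniformly for $t<t_\infty$. Hence $\widehat m$ is a finite-energy solution on $[0,t_\infty]$. By upper semicontinuity, the bound for the slack persists at $t_\infty$. We extend $\widehat m$ to $[0,T]$ by Lemma~\ref{lem:limit}(ii), which preserves this bound by~\eqref{eq:add}. Two different paths separate at some node of the tree, and the corresponding solutions differ at the end of the next time interval. This gives a continuum of solutions.
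\end{proof}

\section{Proof of Theorem~\ref{thm:main} (Non-uniqueness of weak solutions)}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(i)}]
Suppose that there is no continuum of weak solutions. If a weak solution $m$ satisfied $S_m(t_0)>0$ for some $t_0<T$, then Theorem~\ref{thm:branch} with $\delta=S_m(t_0)$ would produce such a continuum. Hence every weak solution satisfies $S_m=0$ on $[0,T)$. In particular, $t\mapsto E(m(t))$ is continuous, so that $m\in C([0,T);H^1(\omega))$.

Suppose that $\ip{q(m(t_1))}\zeta\ne\ip{q(m^0)}\zeta$ for some $t_1<T$ and $\zeta\in C_c^\infty(\omega)$. Then the continuous function $t_0\mapsto\ip{q(m(t_0))}\zeta$ takes a continuum of values on $[0,t_1]$. For each $t_0\in[0,t_1]$, we extend $m|_{[0,t_0]}$ by the solution from Lemma~\ref{lem:limit}(ii). The result $m_{t_0}$ is a weak solution, so its slack vanishes on $[0,T)$. By~\eqref{eq:add} and Lemma~\ref{lem:limit}(ii), we get $q(m_{t_0}(t_1))=q(m(t_0))$. Thus the $m_{t_0}$ form a continuum of weak solutions, which is a contradiction.
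\end{proof}

For part (ii), we show that a small dipole cannot persist if it is free to slide. The estimate is related to the monotonicity formulas on time slices which are used in the partial regularity theory of LLG~\cite{Melcher}.

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(ii)}]
Let $\UU_K$ be the set of all $m^0\in\MM$ with the following property. There exist $x_0\in\omega$, radii $0<2r\le R\le1/K$ with $\overline{B_R(x_0)}\subset\omega$, and $\zeta\in C_c^\infty(B_r(x_0))$ with $|\nabla\zeta|\le1$ such that
\begin{equation}\label{eq:UK}
|\ip{q(m^0)}\zeta|>K\,\frac rR\,\big(E_R(m^0)+R^2\big).
\end{equation}

\textbf{Step 1.} Both sides of~\eqref{eq:UK} are continuous on $\MM$, so $\UU_K$ is open. To prove density, let $m^0\in\MM$ and choose $x_0$ with~\eqref{eq:good}. Fix $\zeta_0\in C_c^\infty(Z)$ with $|\nabla\zeta_0|\le1$ and $\ip{q(\gamma_1)}{\zeta_0}\ne0$. Let $r=R^2$ and $\zeta:=r\zeta_0((\cdot-x_0)/r)$. For the datum $m^0_{r,1}$, the left-hand side of~\eqref{eq:UK} equals $r\,|\ip{q(\gamma_1)}{\zeta_0}|$. By~\eqref{eq:insert}, the right-hand side is $O(rR)$ as $R\to0$. Hence $m^0_{r,1}\in\UU_K$ for small $R$, and Lemma~\ref{lem:insert} proves density. The intersection of the sets $\UU_K$ is dense by the Baire theorem.

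\textbf{Step 2.} Let $K^2>1/T$ and $m^0\in\UU_K$, where we may assume that $x_0=0$. Suppose that $m^0$ does not admit a continuum of weak solutions. We show that $K$ is then bounded in terms of $\alpha$ and $\Gamma$. Fix a smooth $\psi:[0,\infty)\to[0,1]$ with $\psi=1$ on $[0,1/2]$ and $\psi=0$ on $[3/4,\infty)$. Set
\[
X:=0,\qquad Y(x):=\chi(|x|)\,x,\qquad\chi(\varrho):=\psi(\varrho/R)\,(r^2+\varrho^2)^{-1/2}.
\]
Then $|Y|\le1$. For $\varrho\le R/2$, we have $\chi-\varrho|\chi'|=r^2(r^2+\varrho^2)^{-3/2}$. This is positive, and it is at least $1/(3r)$ for $\varrho\le r$. For $\varrho\ge R/2$, we have $\varrho|\chi'|\lesssim1/R$. Thus~\eqref{eq:radial} gives
\begin{equation}\label{eq:poho}
\frac1{3r}\,E(u;B_r)\le\TT(u;Y)+\frac CR\,E(u;B_R)\quad\text{for all }u\in\MM.
\end{equation}

Let $u_n$ be the regularized flows with datum $m^0$ and $\eps_n\to0$. By Lemma~\ref{lem:flow}(i), $\int_0^ta_n\,dt'$ is uniformly bounded. Hence~\eqref{eq:limitass} holds with $\delta=0$, and a subsequence of $u_n$ converges to a weak solution $m$. Since $R^2<T$, part~(i) gives $S_m=0$ and $q(m(t))=q(m^0)$ on $[0,R^2]$. With~\eqref{eq:limit} and $|D(m)|\le\frac12|\nabla m|^2$, we conclude that
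\begin{equation}\label{eq:rigid}
\int_0^{R^2}a_n^2\,dt\to0
\quad\text{and}\quad
4\pi|\ip{q(m^0)}\zeta|\le E(m(t);B_r)\le\liminf_{n\to\infty}E(u_n(t);B_r)
\end{equation}
for all $t\le R^2$.

\textbf{Step 3.} Let $N:=E_R(m^0)+R^2$. In this step, hidden constants depend only on $\alpha$ and $\Gamma$. For large $n$, Lemma~\ref{lem:local} and~\eqref{eq:G3} yield
\[
\sup_{t\le R^2}E(u_n(t);B_R)+\int_0^{R^2}\|F_n\|_{B_R}^2\,dt\lesssim N.
\]
By~\eqref{eq:flow2}, we have $\TT(u_n;Y)=-a_n+\ip{F_n}{Y\cdot\nabla u_n}$. We insert this into~\eqref{eq:poho}, integrate in time, and use the Cauchy--Schwarz inequality. This gives
\[
\frac1r\int_0^{R^2}E(u_n;B_r)\,dt\lesssim\int_0^{R^2}|a_n|\,dt+NR.
\]
By~\eqref{eq:rigid} and the Fatou lemma, $|\ip{q(m^0)}\zeta|\lesssim(r/R)\,N$. In view of~\eqref{eq:UK}, this means that $K\lesssim1$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(iii)}]
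We choose $\Sigma$ with $\Sigma(0)=m^0$ and may assume that $\overline{B_{4r}}\subset\omega$ for some $r>0$. The idea is to collapse a tube of bubbles, which requires only a weak field.

\textbf{Step 1.} Let $\beta\ge0$ be a smooth function on $[0,\infty)$ which vanishes exactly on $[0,r]$. Let $\psi\in C_c^\infty([0,T_0]\times B_{4r})$ be real-valued with $\psi(0,\cdot)=0$ and $\psi=1$ on $[T_0/2,T_0]\times B_{3r}$. Define
\[
\mu(t,x):=T_0-t+\beta(|z|)+\beta(|x_3|),\qquad\xi:=\psi\,z/\mu^8,\qquad m:=\Sigma(\xi).
\]
Then $m=m^0$ at $t=0$ and near $\partial\omega$. Near points with $\mu=0$ and $z\ne0$, the function $1/\xi=\mu^8/z$ is smooth. Hence $m$ is smooth on $[0,T_0]\times\overline\omega$, except on the segment $\{t=T_0,\ z=0,\ |x_3|\le r\}$. Set
\[
f_0:=\alpha\,\partial_tm+m\times\partial_tm-\Delta m-|\nabla m|^2m.
\]
In the region $\{t>T_0/2,\ |z|<r,\ |x_3|<2r\}$, which contains the segment, $\psi=1$ and $\mu$ is independent of $z$. There, $z\mapsto m$ is conformal and hence a harmonic map, so that
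\[
f_0=\alpha\,\partial_tm+m\times\partial_tm-\partial_3^2m-|\partial_3m|^2m.
\]
For $i\ge1$, we have $|(\xi\cdot\nabla_\xi)^i\Sigma(\xi)|\lesssim|\xi|/(1+|\xi|^2)$. In this region, the derivatives of $m$ of order $i\in\{1,2,3\}$ with respect to $(t,x_3)$ are therefore $\lesssim\mu^{-i}|\xi|/(1+|\xi|^2)$. It follows that
\[
|\partial_tm|+|f_0|+|\partial_tf_0|\lesssim\mu^{-3}|\xi|^{-1/2}=\mu\,|z|^{-1/2}.
\]
Outside the region, these functions are bounded. Since $|z|^{-1/2}\in L^2(\omega)$, dominated convergence shows that $m,f_0\in C^1([0,T_0];L^2(\omega))$. We extend $f:=f_0-\pi(m)$ to a function in $C^1([0,T];L^2(\omega))$.

\textbf{Step 2.} By construction, $m$ is a smooth solution of~\eqref{eq:llg} on $[0,T_0)$, and hence $S_m=0$ there. This implies that $m$ is a finite-energy solution on $[0,T_0]$ and that $E(m(t))$ converges as $t\uparrow T_0$. For $t$ close to $T_0$ and $|x_3|<r$, the disk $\{|z|<(T_0-t)^8\}$ is mapped onto a hemisphere. The cylinder formed by these disks therefore carries at least the energy $4\pi r$, and it shrinks to the axis. By weak lower semicontinuity,
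\[
E\big(m(T_0);\omega\cap\{|z|>\varrho\}\big)\le\lim_{t\uparrow T_0}E(m(t))-4\pi r\quad\text{for all }\varrho>0.
\]
Thus $S_m(T_0)\ge4\pi r$. Theorem~\ref{thm:branch} with $t_0=T_0$ and $\delta=4\pi r$ concludes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:ellg} (Non-uniqueness for ELLG)}\label{sec:proofellg}

\begin{proof}[Proof of Theorem~\ref{thm:ellg}]
We eliminate $h$ and verify~\eqref{eq:G1}--\eqref{eq:G2}. Let $\mathcal A$ be the nonnegative self-adjoint operator on $L^2(\Omega)$ associated with the closed form $\mu_0^{-1}\ip{\sigma^{-1}\nabla\times h}{\nabla\times\zeta}_\Omega$ on $H(\operatorname{curl};\Omega)$. For $u\in H^1(0,T;L^2(\omega))$, set
\[
h[u](t):=e^{-t\mathcal A}\big(h^0+m^0-u(0)\big)-\int_0^te^{-(t-t')\mathcal A}\,\partial_tu(t')\,dt'.
\]
This is the mild solution of $\partial_th+\mathcal Ah=-\partial_tu$, and it belongs to $C([0,T];L^2(\Omega))$. In integrated form, it satisfies
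\[
h[u](t)+u(t)+\mathcal A\int_0^th[u]\,dt'=h^0+m^0.
\]
For two functions $u$ and $v$, the primitive $W(t):=\int_0^t(h[u]-h[v])\,dt'$ thus solves $\partial_tW+\mathcal AW=v-u$ with $W(0)=0$. Testing with $\partial_tW$, we obtain
\[
\|h[u]-h[v]\|_{(0,t)\times\Omega}\le\|u-v\|_{\omega_t}\quad\text{for all }t\in(0,T].
\]
By density, $h[\cdot]$ extends to $L^2(\omega_T)$. Hence $g[u]:=\pi(u)+f+h[u]|_{\omega_T}$ satisfies~\eqref{eq:G1}--\eqref{eq:G2} with $C_g=\|\pi\|+1$. Since $\|h[0](t)\|_\Omega\le\|h^0\|_\Omega+|\omega|^{1/2}$, the constant $\Gamma$ is bounded in terms of $|\omega|$, $\pi$, $f$, and $\|h^0\|_\Omega$.

Now let $m\in H^1(0,t_0;L^2(\omega))$ with $m(0)=m^0$. The datum $h^0$ lies in the form domain of $\mathcal A$. By maximal $L^2$-regularity for self-adjoint operators, $h[m]$ is the unique solution of~\eqref{eq:eddy} with $h(0)=h^0$ in $H^1(0,t_0;L^2(\Omega))\cap L^\infty(0,t_0;H(\operatorname{curl};\Omega))$. Thus $(m,h)$ is a finite-energy solution of ELLG if and only if $h=h[m]$ and $m$ is a finite-energy solution of~\eqref{eq:llg} for the operator $g$. Testing~\eqref{eq:eddy} with $h$ gives
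\[
\frac12\frac d{dt}\|h\|_\Omega^2+\mu_0^{-1}\|\sigma^{-1/2}\nabla\times h\|_\Omega^2=-\ip h{\partial_tm}.
\]
Since $\pi$ is self-adjoint, it follows that $S_{m,h}=S_m$. The assertions now follow from Theorem~\ref{thm:branch} and Theorem~\ref{thm:main}(i)--(ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFKL} G.~Akrivis, M.~Feischl, B.~Kov\'acs, and C.~Lubich. Higher-order linearly implicit full discretization of the Landau--Lifshitz--Gilbert equation. \emph{Math. Comp.} 90 (2021), 995--1038.

\bibitem{AFP} M.~Ald\'e, M.~Feischl, and D.~Praetorius. BDF2-type integrator for Landau--Lifshitz--Gilbert equation in micromagnetics: unconditional weak convergence to weak solutions. Preprint, 2025.

\bibitem{Alouges} F.~Alouges. A new finite element scheme for Landau--Lifchitz equations. \emph{Discrete Contin. Dyn. Syst. Ser. S} 1 (2008), 187--196.

\bibitem{AKST} F.~Alouges, E.~Kritsikis, J.~Steiner, and J.-C.~Toussaint. A convergent and precise finite element scheme for Landau--Lifschitz--Gilbert equation. \emph{Numer. Math.} 128 (2014), 407--430.

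\bibitem{AS} F.~Alouges and A.~Soyeur. On global weak solutions for Landau--Lifshitz equations: existence and nonuniqueness. \emph{Nonlinear Anal.} 18 (1992), 1071--1084.

\bibitem{BP} S.~Bartels and A.~Prohl. Convergence of an implicit finite element method for the Landau--Lifshitz--Gilbert equation. \emph{SIAM J. Numer. Anal.} 44 (2006), 1405--1419.

\bibitem{BDH} M.~Bertsch, R.~Dal Passo, and R.~van der Hout. Nonuniqueness for the heat flow of harmonic maps on the disk. \emph{Arch. Ration. Mech. Anal.} 161 (2002), 93--112.

\bibitem{BDP} M.~Bertsch, R.~Dal Passo, and A.~Pisante. Point singularities and nonuniqueness for the heat flow for harmonic maps. \emph{Comm. Partial Differential Equations} 28 (2003), 1135--1160.

\bibitem{Bethuel} F.~Bethuel. A characterization of maps in $H^1(B^3,S^2)$ which can be approximated by smooth maps. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990), 269--286.

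\bibitem{BBC} F.~Bethuel, H.~Brezis, and J.-M.~Coron. Relaxed energies for harmonic maps. In \emph{Variational Methods (Paris, 1988)}, Birkh\"auser, 1990, 37--52.

\bibitem{BCGS} F.~Bethuel, J.-M.~Coron, J.-M.~Ghidaglia, and A.~Soyeur. Heat flows and relaxed energies for harmonic maps. In \emph{Nonlinear Diffusion Equations and Their Equilibrium States 3}, Birkh\"auser, 1992, 99--109.

\bibitem{BCL} H.~Brezis, J.-M.~Coron, and E.~H.~Lieb. Harmonic maps with defects. \emph{Comm. Math. Phys.} 107 (1986), 649--705.

\bibitem{Coron} J.-M.~Coron. Nonuniqueness for the heat flow of harmonic maps. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990), 335--344.

\bibitem{DIP} G.~Di Fratta, M.~Innerberger, and D.~Praetorius. Weak-strong uniqueness for the Landau--Lifshitz--Gilbert equation in micromagnetics. \emph{Nonlinear Anal. Real World Appl.} 55 (2020), 103122.

\bibitem{DPPRS} G.~Di Fratta, C.-M.~Pfeiler, D.~Praetorius, M.~Ruggeri, and B.~Stiftner. Linear second-order IMEX-type integrator for the (eddy current) Landau--Lifshitz--Gilbert equation. \emph{IMA J. Numer. Anal.} 40 (2020), 2802--2838. Numbered statements refer to the preprint arXiv:1711.10715.

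\bibitem{DS} E.~Dumas and F.~Sueur. On the weak solutions to the Maxwell--Landau--Lifshitz equations and to the Hall--Magneto--Hydrodynamic equations. \emph{Comm. Math. Phys.} 330 (2014), 1179--1225.

\bibitem{GGM} P.~Germain, T.-E.~Ghoul, and H.~Miura. On uniqueness for the harmonic map heat flow in supercritical dimensions. \emph{Comm. Pure Appl. Math.} 70 (2017), 2247--2299.

\bibitem{HKL} R.~Hardt, D.~Kinderlehrer, and F.-H.~Lin. Stable defects of minimizers of constrained variational principles. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 5 (1988), 297--322.

\bibitem{Lions} P.-L.~Lions. The concentration-compactness principle in the calculus of variations. The limit case, part~2. \emph{Rev. Mat. Iberoamericana} 1 (1985), no.~2, 45--121.

\bibitem{Melcher} C.~Melcher. Existence of partially regular solutions for Landau--Lifshitz equations in $\R^3$. \emph{Comm. Partial Differential Equations} 30 (2005), 567--587.

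\bibitem{Pisante} A.~Pisante. Reverse bubbling of currents and harmonic heat flows with prescribed singular set. \emph{Calc. Var. Partial Differential Equations} 19 (2004), 337--378.

\bibitem{Riviere} T.~Rivi\`ere. Everywhere discontinuous harmonic maps into spheres. \emph{Acta Math.} 175 (1995), 197--226.

\bibitem{SU} R.~Schoen and K.~Uhlenbeck. Boundary regularity and the Dirichlet problem for harmonic maps. \emph{J. Differential Geom.} 18 (1983), 253--268.

\bibitem{Thiaville} A.~Thiaville, J.~M.~Garc\'ia, R.~Dittrich, J.~Miltat, and T.~Schrefl. Micromagnetic study of Bloch-point-mediated vortex core reversal. \emph{Phys. Rev. B} 67 (2003), 094410.

\bibitem{Topping} P.~Topping. Reverse bubbling and nonuniqueness in the harmonic map flow. \emph{Int. Math. Res. Not.} (2002), no.~10, 505--520.

\bibitem{WZZ} J.~Wei, Q.~Zhang, and Y.~Zhou. Finite-time singularity formations for the Landau--Lifshitz--Gilbert equation in dimension two. arXiv:2210.05800.

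\bibitem{Ziener} D.~Ziener. Nonconstant weakly harmonic maps with constant trace. arXiv:2609.14760.

\end{thebibliography}

\end{document}
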